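\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{definition}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prp}[thm]{\sc Proposition}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{claim}[thm]{\sc Claim}
\newtheorem{fct}[thm]{\sc Fact}
\newtheorem{defi}[thm]{\sc Definition}
\newtheorem{problem}{\sc Problem}

\renewcommand{\phi}{\varphi}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\res}{{\upharpoonright}}

\begin{document}

\begin{center}
{\Large\sc There May Be No $\I$-Ultrafilters\\[0.5ex] for Any $F_{\sigma\delta}$ Ideal}
\end{center}
\begin{center}
Claude\\
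Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small {\bf Abstract.} We construct a model of $\cof(\mathcal N)=\aleph_1<\cc$ in which every filter generated by fewer than $\cc$ sets is Kat\v{e}tov below every ultrafilter. In this model, for an arbitrary ideal $\I$ on $\omega$, $\I$-ultrafilters exist only if they exist generically, and there is no $\I$-ultrafilter for any $F_{\sigma\delta}$ ideal. In particular, \textsf{ZFC} does not prove that there is an $\I$-ultrafilter for the ideal of sets of asymptotic density zero. This strengthens both Shelah's theorem on nowhere dense ultrafilters and Cancino-Manr\'iquez's theorem on $F_\sigma$ ideals. By a result of Guzm\'an and Hru\v{s}\'ak, $F_{\sigma\delta}$ cannot be replaced by $F_{\sigma\delta\sigma}$.}
\end{quote}

\section{Introduction and Preliminaries}

Baumgartner \cite{baum} observed that many classes of ultrafilters can be described by a single scheme, whose parameter is a notion of smallness. The scheme covers $P$-points, Ramsey ultrafilters and nowhere dense ultrafilters, and it has become a standard way of classifying ultrafilters on $\omega$ (see \cite{hrusak}).

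\begin{defi}
Let $\I$ be an ideal, $\W$ a filter and $\U$ an ultrafilter on $\omega$.
\begin{enumerate}[label=(\roman*)]
\item $\U$ is an \emph{$\I$-ultrafilter} if every $f\in\omega^\omega$ maps some member of $\U$ to a member of $\I$.
\item $\W$ is \emph{Kat\v{e}tov below} $\U$, written $\W\leq_K\U$, if there is $f\in\omega^\omega$ with $f^{-1}[A]\in\U$ for all $A\in\W$.
\item $\I$-ultrafilters \emph{exist generically} if each filter with fewer than $\cc$ generators is contained in an $\I$-ultrafilter.
\end{enumerate}
\end{defi}

Thus $\U$ is an $\I$-ultrafilter exactly when the dual filter $\I^*$ is not Kat\v{e}tov below $\U$.

The basic question is for which ideals \textsf{ZFC} proves that $\I$-ultrafilters exist. Shelah showed that there may be no $P$-points (see \cite{wimmers}), and later that there may be no nowhere dense ultrafilters \cite{nwd}. Cancino-Manr\'iquez \cite{cancino} found a model with no $\I$-ultrafilter for any $F_\sigma$ ideal. In the other direction, Guzm\'an and Hru\v{s}\'ak \cite{pospisil} exhibited an $F_{\sigma\delta\sigma}$ ideal whose ultrafilters exist generically in \textsf{ZFC}. They also showed that \emph{generic} existence may fail for all $F_{\sigma\delta}$ ideals. These results leave open the existence question for $F_{\sigma\delta}$ ideals, a class containing the nowhere dense ideal and all analytic $P$-ideals. Its best known instance concerns the ideal $\mathcal Z$ of sets of asymptotic density zero.

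Non-existence is usually much harder to arrange than the failure of generic existence. The Laver ultrafilters of Horvath and \"Ozalp \cite{laver}, which were the starting point of this work, illustrate the difference. Their generic existence is governed by a cardinal invariant, and fails in both the Sacks and the Silver model. They exist in the first model, and a separate argument, adapted from Chodounsk\'y and Guzm\'an \cite{silver}, is needed to exclude them from the second. We show that the difference can be removed for all ideals at once, while all the invariants of Cicho\'n's diagram stay small.

\begin{thm}\label{main}
Assume $2^{\aleph_1}=\aleph_2$. There is a ccc forcing extension in which $\cof(\mathcal N)=\aleph_1$, $\cc=\aleph_2$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Every filter generated by fewer than $\cc$ sets is Kat\v{e}tov below every ultrafilter.
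\item For every ideal $\I$ on $\omega$, $\I$-ultrafilters exist if and only if they exist generically.
\item There is no $\I$-ultrafilter for any $F_{\sigma\delta}$ ideal $\I$.
\end{enumerate}
\end{thm}

By \cite{pospisil}, (iii) cannot be extended to $F_{\sigma\delta\sigma}$ ideals. Note that (i) alone is trivial under $\mathfrak p=\cc$, where small filters have pseudo-intersections. Its strength here comes from $\cof(\mathcal N)=\aleph_1$, which provides a rich supply of $\aleph_1$-generated filters.

\begin{cor}
It is consistent that $Q$-points exist, while there are no $\mathcal Z$-ultrafilters, no nowhere dense ultrafilters, no Hausdorff ultrafilters and no hereditarily rapid ultrafilters.
\end{cor}

Indeed, $\mathfrak d=\aleph_1$ yields $Q$-points, Hausdorff ultrafilters are the $\I$-ultrafilters for an $F_\sigma$ ideal \cite{hausdorff}, and hereditarily rapid ultrafilters are $\I$-ultrafilters for the summable ideal. The absence of $\mathcal Z$-ultrafilters has further known consequences. Every new real destroys every ultrafilter of the model, by Chodounsk\'y, Guzm\'an and Hru\v{s}\'ak \cite{HL}. Also, by a theorem of Guzm\'an included in \cite{isbell}, every ultrafilter is Tukey top, a statement first shown consistent by Cancino-Manr\'iquez and Zapletal \cite{isbell}.

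For each $\aleph_1$-generated filter $\W$ we add $\aleph_2$ functions, arranged so that a pigeonhole argument finds among them a witness to $\W\leq_K\U$, whatever $\U$ is. The forcing never refers to ultrafilters. The difficulty is that the functions are constrained by a family of slaloms witnessing $\cof(\mathcal N)=\aleph_1$, and these slaloms must in turn capture all reals defined from the functions. We therefore add both simultaneously.

Some ingredients have well-known ancestors. Playing $\aleph_2$ generic reals against a dominating family of size $\aleph_1$ is the mechanism behind the Silver product proofs that there may be no $P$-points \cite{silver,easy}. The slaloms are added by a form of localization forcing (see \cite{BJ}). Our reduction lemma is modelled on the complete embedding arguments for Souslin ccc iterations \cite{souslin} and for iterations along templates \cite{template}. Letting some generic reals idle while others meet dense sets is familiar from Mostowski's blockchain construction (see \cite{block}).

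The sections are arranged as follows.
\begin{itemize}
\item In \S\ref{sec:comb} we isolate combinatorial statements which imply (i) and (iii).
\item In \S\ref{sec:forcing} we define the forcing and prove its extension properties.
\item In \S\ref{sec:red} we show that each dense open set can be met by changing a condition only below a fixed countable level. This also gives the chain condition.
\item In \S\ref{sec:ext} we analyse the generic extension and prove Theorem \ref{main}. A few questions are collected at the end.
\end{itemize}

\subsection*{Notation and Terminology}
Filters and ultrafilters are on $\omega$, are proper and contain the cofinite sets. The dual conventions apply to ideals, and $\I^+=\mathcal P(\omega)\setminus\I$. ``Almost all'' means all but finitely many. A \emph{slalom} is a sequence $\phi=\langle\phi(n):n\in\omega\rangle$ with $|\phi(n)|\leq n$. It \emph{captures} $g$ if $g(n)\in\phi(n)$ for almost all $n$. Finite objects are coded by natural numbers when convenient. By Bartoszy\'nski's theorem (see \cite[\S2.3]{BJ}), $\cof(\mathcal N)$ is the least number of slaloms needed to capture all members of $\omega^\omega$. A \emph{tree} is a nonempty set of finite sequences containing the initial segments of its members. Stronger forcing conditions are smaller.

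\section{Two Combinatorial Criteria}\label{sec:comb}

We begin with the configuration that the forcing will add.

\begin{defi}
Let $\langle\phi_i:i<\omega_1\rangle$ be slaloms and $\langle A_i:i<\omega_1\rangle$ subsets of $\omega$. An \emph{array} for these sequences is a family $\langle f_{\xi,\alpha}:\xi,\alpha<\omega_2\rangle$ in $\omega^\omega$ such that, for all $Y\in[\omega_2]^{\aleph_2}$ and $i<\omega_1$, the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item There are distinct $\xi,\xi'\in Y$ such that, for all $\alpha,\alpha'<\omega_2$,
\[\phi_i\big(\min\{f_{\xi,\alpha}(k),f_{\xi',\alpha'}(k)\}\big)\subseteq k\quad\text{for almost all }k.\]
\item For all $\xi<\omega_2$ and $n\in\omega$, there are distinct $\alpha,\beta\in Y$ and a finite $E\subseteq\omega\setminus\{n\}$ such that
\[\{k:f_{\xi,\alpha}(k)=u\text{ and }f_{\xi,\beta}(k)=u'\}\]
is finite whenever $u,u'\notin A_i\cup E$.
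\end{enumerate}
\end{defi}

\begin{prp}\label{prp:array}
Suppose that every member of $\omega^\omega$ is captured by some $\phi_i$, that $\{A_i:i<\omega_1\}$ is a base of the filter $\W$, and that there is an array for these sequences. Then $\W\leq_K\U$ for every ultrafilter $\U$.
\end{prp}

\begin{proof}
We first find $\xi$ such that no $f_{\xi,\alpha}$ is finite-to-one on a member of $\U$. If there is none, choose for each $\xi$ a function $f_{\xi,\alpha_\xi}$ which is finite-to-one on some $X_\xi\in\U$, and put
\[g_\xi(m)=\max\big(\{0\}\cup\{k\in X_\xi:f_{\xi,\alpha_\xi}(k)=m\}\big).\]
One $\phi_i$ captures $g_\xi$ for $\aleph_2$ many $\xi$. Take $\xi,\xi'$ among these as in (A1). For sufficiently large $k\in X_\xi\cap X_{\xi'}$, the number $m=\min\{f_{\xi,\alpha_\xi}(k),f_{\xi',\alpha_{\xi'}}(k)\}$ satisfies $g_\xi(m),g_{\xi'}(m)\in\phi_i(m)\subseteq k$. But one of $g_\xi(m),g_{\xi'}(m)$ is at least $k$, a contradiction.

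Fix such a $\xi$ and write $f_\alpha=f_{\xi,\alpha}$. For each $n$, at most $\aleph_1$ many $\alpha$ satisfy $f_\alpha^{-1}[\{n\}]\in\U$. Otherwise (A2), applied with $n\notin A_i$ and $u=u'=n$, would give a finite member of $\U$. Hence, for $\aleph_2$ many $\alpha$, the function $f_\alpha$ is not constant on any member of $\U$.

Suppose that none of these functions witnesses $\W\leq_K\U$. Then for some $i$ we have $f_\alpha^{-1}[A_i]\notin\U$ for $\aleph_2$ many of these $\alpha$. Take $\alpha,\beta$ among them and $E$ as in (A2). On some member of $\U$, both $f_\alpha$ and $f_\beta$ avoid $A_i\cup E$, and there $\max\{f_\alpha,f_\beta\}$ is finite-to-one. On a member of $\U$ this maximum coincides with one of the two functions, contrary to the choice of $\xi$.
\end{proof}

To deduce (iii) from (i), we must extend the dual of each $F_{\sigma\delta}$ ideal to an $\aleph_1$-generated filter. That this is consistently possible is due to Guzm\'an and Hru\v{s}\'ak \cite{pospisil}. We prove a version of their result under a hypothesis suited to our model, using the following separation theorem.

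\begin{fct}[Solecki \cite{solecki}; see also \cite{DSR,LR}]\label{fct:sep}
If $\I$ is an $F_{\sigma\delta}$ ideal on a countable set, then there is an $F_\sigma$ set $K$ with $\I\subseteq K$ and $K\cap\I^*=\emptyset$.
\end{fct}

Call $\mathcal R\subseteq\mathcal P(\omega)$ \emph{slim} if for every $g\in\omega^\omega$ a single slalom captures $n\mapsto A\cap g(n)$ for all $A\in\mathcal R$.

\begin{prp}\label{prp:slim}
Suppose that $\mathfrak d=\aleph_1$ and that $\mathcal P(\omega)$ is an increasing union of slim sets $\mathcal R_\eta$, $\eta<\omega_1$. Then the dual of every $F_{\sigma\delta}$ ideal $\I$ is contained in a filter generated by $\aleph_1$ sets.
\end{prp}

\begin{proof}
For $Y\in\I^+$, apply Fact \ref{fct:sep} to $\I\cap\mathcal P(Y)$. We obtain compact sets $K^Y_m\subseteq\mathcal P(Y)$, $m\in\omega$, which cover $\I\cap\mathcal P(Y)$ and contain no set $Y\setminus A$ with $A\in\I$. We may take them to be closed under subsets. Let $\mathcal X^Y_m=[Y]^{<\omega}\setminus K^Y_m$. Then:
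\begin{enumerate}[label=(\alph*)]
\item each $A\in\I$ is disjoint from some member of $\mathcal X^Y_m$, since $K^Y_m$ is closed;
\item if $Z$ includes a member of $\mathcal X^Y_m$ for every $m$, then $Z\cap Y\in\I^+$.
\end{enumerate}
As $\I$ is analytic and $\mathfrak d=\aleph_1$, we can write $\I=\bigcup_{\eta<\omega_1}C_\eta$ with each $C_\eta$ compact.

We construct sets $Y_\eta$, $\eta<\omega_1$, all of whose finite intersections are in $\I^+$. At stage $\eta$, let $\langle\mathcal X_n:n\in\omega\rangle$ list the families $\mathcal X^Y_m$, where $Y$ is $\omega$ or a finite intersection of earlier sets. Write $\bigcup_{\zeta\leq\eta}C_\zeta$ as an increasing union of compact sets $L_n$. By (a) and compactness, there is $g(n)$ such that for any $n$ or fewer members of $L_n$, some $s\in\mathcal X_n$ with $s\subseteq g(n)$ is disjoint from all of them.

Let $\psi$ witness the slimness of $\mathcal R_\eta$ for $g$. Choose $s_n\in\mathcal X_n$ with $s_n\subseteq g(n)$, disjoint from every member of $\psi(n)$ of the form $A\cap g(n)$ with $A\in L_n$. Put $Y_\eta=\bigcup_n s_n$. By (b), the construction can continue.

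If $A\in\I$, then $A\in\mathcal R_\eta\cap\bigcup_{\zeta\leq\eta}C_\zeta$ for some $\eta$. At that stage $A$ misses almost all $s_n$, so $A\cap Y_\eta$ is finite. Hence the $Y_\eta$ and the cofinite sets generate a filter containing $\I^*$.
\end{proof}

\section{The Forcing Notion}\label{sec:forcing}

By a theorem of Todor\v{c}evi\'c \cite{todor}, we may fix a colouring $c:[\omega_2]^2\to\omega_1$ which takes all values on $[Y]^2$ for every $Y\in[\omega_2]^{\aleph_2}$. Let $\lambda=2^{\beth_{\omega_1}}$ and let $\Xi$ be the set of functions from $\omega_1$ to $\lambda$, so that $|\Xi|=\lambda$. We define a forcing $\PP$ of size $\lambda$, and pass to a complete suborder of size $\aleph_2$ only at the end.

A \emph{block} is a pair $\gamma=(x,\xi)\in\Xi\times\omega_2$, and a \emph{coordinate} is a pair $(\gamma,\alpha)$ with $\gamma$ a block and $\alpha<\omega_2$. Each $x$ will code a sequence of names for sets $A_i$, and the functions attached to the coordinates $((x,\xi),\alpha)$ will form the corresponding array.

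\subsection*{States}

We first describe the finite working part of a condition.

\begin{defi}
A \emph{state} $b$ consists of a number $N\in\omega$, a function $f_{\gamma,\alpha}:N\to\omega$ for each coordinate in a finite set called the \emph{domain} of $b$, and, for every $i<\omega_1$, the following \emph{registers of level $i$}:
\begin{itemize}
\item a finite sequence $\phi_i$ of subsets of $N$, with $|\phi_i(n)|\leq n$;
\item for each block $\gamma$, a finite partial function $a_{\gamma,i}$ from $\omega$ to $2$, a finite set $H_{\gamma,i}\subseteq\omega_2$, and a possibly undefined number $v_{\gamma,i}\in\omega$;
\item for each block $\gamma$ and each $e\in[\omega_2]^2$ with $c(e)=i$, a possibly undefined finite set $E_{\gamma,e}\subseteq\omega$.
\end{itemize}
A register of type $\phi$, $a$ or $H$ is \emph{blank} if it is empty, and one of type $v$ or $E$ is \emph{blank} if it is undefined. We say that $i$ is \emph{active} in $\gamma$ if $v_{\gamma,i}$ is defined, and that $e$ is \emph{sealed} in $\gamma$ if $E_{\gamma,e}$ is defined. We require the following.
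\begin{enumerate}[label=(S\arabic*)]
\item Only finitely many registers of types $\phi,a,v,E$ are not blank. The sets $H_{\gamma,i}$ decrease with $i$ and are eventually empty, and $H_{\gamma,0}=\emptyset$ for almost all $\gamma$.
\item If $a_{\gamma,i}(n)=0$, then $n\in H_{\gamma,i}$.
\item If $v=v_{\gamma,i}$ is defined, then $v<|\phi_i|$ and $v\notin H_{\gamma,i}$. Moreover, $v$ is \emph{certified} for every $e\in[H_{\gamma,i}]^2$ with $c(e)<i$, meaning that $a_{\gamma,c(e)}(v)=1$ or $v\in E_{\gamma,e}$.
\end{enumerate}
\end{defi}

Superscripts will indicate the state or condition to which a component belongs. The function $a_{\gamma,i}$ approximates the characteristic function of $A_i$. The set $H_{\gamma,i}$ has two uses: it lists the $\alpha$ for which (A1) is being enforced at level $i$, and its finite members are numbers that $v_{\gamma,i}$ must avoid.

The \emph{height} of $\alpha$ in $\gamma$ is the least $i$ with $\alpha\notin H_{\gamma,i}$. Put
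\[B_{\gamma,e}=\{n:a_{\gamma,c(e)}(n)=0\}\setminus E_{\gamma,e}\]
if $e$ is sealed in $\gamma$, and $B_{\gamma,e}=\emptyset$ otherwise. The \emph{rest value} of $\alpha$ in $\gamma$ is
\[\rho_\gamma(\alpha)=\min\{v_{\gamma,i}:i\text{ is active in }\gamma\text{ and }\alpha\in H_{\gamma,i}\}.\]
If there is no such $i$, we let $\rho_\gamma(\alpha)=\min(\omega\setminus H_{\gamma,0})$.

\begin{lem}\label{lem:safe}
Let $e=\{\alpha,\beta\}$. Then $B_{\gamma,e}\subseteq H_{\gamma,0}$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $i$ is active in $\gamma$ and $e\subseteq H_{\gamma,i}$, then $v_{\gamma,i}\notin B_{\gamma,e}$.
\item If the height of $\alpha$ in $\gamma$ is at most that of $\beta$, then $\rho_\gamma(\alpha)\notin B_{\gamma,e}$.
\end{enumerate}
\end{lem}

\begin{proof}
By (S2), $B_{\gamma,e}\subseteq H_{\gamma,c(e)}\subseteq H_{\gamma,0}$. If $c(e)\geq i$, then $B_{\gamma,e}\subseteq H_{\gamma,i}$, which omits $v_{\gamma,i}$. If $c(e)<i$, then $v_{\gamma,i}$ is certified for $e$. This proves (i), and (ii) follows.
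\end{proof}

\begin{defi}
A \emph{column} for $b$ is a function $z$ from the domain of $b$ to $\omega$. For $i$ active in $\gamma$, we call $z$ \emph{$i$-quiet on $\gamma$} if, for all $(\gamma,\alpha)$ in the domain,
\[z(\gamma,\alpha)<|\phi_i|\ \text{ when }\alpha\in H_{\gamma,i},\qquad z(\gamma,\alpha)=\rho_\gamma(\alpha)\ \text{ when }\alpha\notin H_{\gamma,i}.\]
The column is \emph{legal} if the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item For distinct $(\gamma,\alpha),(\gamma,\beta)$ in the domain, $z(\gamma,\alpha)$ and $z(\gamma,\beta)$ do not both belong to $B_{\gamma,\{\alpha,\beta\}}$.
\item If $\xi\neq\xi'$ and $i=c(\{\xi,\xi'\})$ is active in both $(x,\xi)$ and $(x,\xi')$, then $z$ is $i$-quiet on at least one of these blocks.
\end{enumerate}
\end{defi}

The \emph{rest column} $z(\gamma,\alpha)=\rho_\gamma(\alpha)$ is quiet on every block at every active level. By Lemma \ref{lem:safe}, it is legal.

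\begin{defi}
For states, $b'\leq b$ means that $b'$ is reached from $b$ through a finite sequence of states, by steps of two kinds.
\begin{itemize}
\item A \emph{column step} increases $N$ by one and appends a legal column to the functions $f_{\gamma,\alpha}$. Nothing else changes.
\item A \emph{static step} keeps $N$ and the existing functions. It may enlarge the domain, end-extend the $\phi_i$, enlarge the $a_{\gamma,i}$ and $H_{\gamma,i}$, seal unsealed pairs, and define or change the $v_{\gamma,i}$. Active levels remain active.
\end{itemize}
\end{defi}

A \emph{support} is a countable set $S\subseteq\Xi\cup\omega_2$, closed under $c$, such that $\delta_S=S\cap\omega_1$ is a nonzero limit ordinal. An \emph{$S$-block} is a block $(x,\xi)$ with $x,\xi\in S$, and an \emph{$S$-coordinate} is a coordinate $(\gamma,\alpha)$ with $\gamma$ an $S$-block and $\alpha\in S$. The \emph{$S$-registers} are the $\phi_i$ with $i<\delta_S$, together with all registers of level below $\delta_S$ belonging to $S$-blocks. Note that $S$-registers of types $H$ and $E$ may involve ordinals outside $S$.

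Let $b|S$ be the state obtained by deleting the functions at non-$S$-coordinates and making all non-$S$-registers blank.

\begin{lem}\label{lem:lift}
Let $S$ be a support.
\begin{enumerate}[label=(\roman*)]
\item $b\leq b|S$, and $b'\leq b$ implies $b'|S\leq b|S$.
\item If $s=s|S\leq b|S$, then there is $b'\leq b$ such that $b'|S=s$ and all non-$S$-registers are the same in $b'$ as in $b$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A static step leads from $b|S$ to $b$, and static steps restrict to static steps. If $\gamma$ is an $S$-block, $i<\delta_S$ and $\alpha\notin H_{\gamma,i}$, then $\rho_\gamma(\alpha)$ is the same in $b$ and $b|S$. Hence legal columns restrict to legal columns.

(ii) By (i) we may assume that every state on the way from $b|S$ to $s$ equals its own restriction, so it suffices to treat one step. For a static step, take the $S$-registers and the functions at $S$-coordinates from $s$, and everything else from $b$. The sets $H_{\gamma,i}$ still decrease with $i$. An instance of (S3) for an $S$-register $v_{\gamma,i}$ involves only $S$-registers, and holds as in $s$. Any other instance holds as in $b$, since $H_{\gamma,i}$ is unchanged, $\phi_i$ can only grow, and certification persists.

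Now let $z$ be a legal column for $b|S$. We extend it to a legal column for $b$. On non-$S$-blocks use the rest values. Let $\gamma$ be an $S$-block. If $z$ is not quiet on $\gamma$ at any level, give its remaining coordinates the value $\min(\omega\setminus H_{\gamma,0})$, which ensures (L1). Otherwise let $i<\delta_S$ be largest such that $z$ is $i$-quiet on $\gamma$, and for $(\gamma,\beta)$ in the domain with $\beta\notin S$ put
\[z(\gamma,\beta)=\begin{cases}\rho_\gamma(\beta)&\text{if }\beta\notin H_{\gamma,i},\\ \min\{v_{\gamma,j}:j\leq i\text{ is active in }\gamma\}&\text{if }\beta\in H_{\gamma,i}.\end{cases}\]
Consider a pair $\{\alpha,\beta\}$ with $\beta\notin S$. If it is contained in $H_{\gamma,i}$, then (L1) follows from Lemma \ref{lem:safe}(i). If not, a member of least height lies outside $H_{\gamma,i}$ and so has its rest value, and Lemma \ref{lem:safe}(ii) applies. For pairs inside $S$, (L1) is inherited from $b|S$.

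If the original column was $j$-quiet on $\gamma$, then $j\leq i$, and the displayed formula shows that the extended column is $j$-quiet on $\gamma$ too. As $S$ is closed under $c$, this gives (L2) for two $S$-blocks. In every other instance of (L2), one block has its rest values.
\end{proof}

\subsection*{Conditions}

By recursion on $l\leq\omega_1$ we define preorders $\PP_l$ and, for $l<\omega_1$, the \emph{promises of level $l$} and the \emph{guards} $\Gamma_{x,l}$ for $x\in\Xi$. A promise plays the part of a name for a function that $\phi_l$ has to capture. A guard plays the part of a name for $A_l$.

A promise $\tau$ of level $l$ consists of $l$, a \emph{weight} $w\in\omega$, a finite set $R(\tau)\subseteq\PP_l$, and a tree $T$ of finite sequences of pairs $(R,o)$, with $R\subseteq\PP_l$ finite and $o\in[\omega]^{\leq w}$. It is subject to (T1) and (T2) below. We call $o$ the \emph{output} of $(R,o)$. For $t\in T$, the promise $\tau_t$ has the same level and weight, has the tree $\{t':t^\frown t'\in T\}$, and $R(\tau_t)$ is the union of $R(\tau)$ and the sets $R$ occurring in $t$.

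A condition will be a pair $p=(b^p,\Pi^p)$, where $b^p$ is a state and $\Pi^p$ is a finite set of promises. The order does not depend on $l$.

\begin{defi}
We let $q\leq p$ if $b^q\leq b^p$ and every $\tau\in\Pi^p$, of level $i$ say, has a node $t$ of length $|\phi_i^q|-|\phi_i^p|$ such that $\tau_t\in\Pi^q$ and, for each $m<|t|$, the output of $t(m)$ is contained in $\phi_i^q(|\phi_i^p|+m)$.

We write $q\leq_i p$ if, in addition, $q$ and $p$ have the same registers and promises at all levels $\geq i$.
\end{defi}

These relations are transitive. We write $p\leq R$ if $p\leq r$ for every $r\in R$, and $\wt_i(p)$ for the total weight of the promises of level $i$ in $p$. Each guard $\Gamma_{x,i}$ will be a countable subset of $\PP_i\times\omega\times2$. We say that $p$ \emph{verifies} $(n,\varepsilon)$ for $\Gamma_{x,i}$ if $p\leq r$ for some $(r,n,\varepsilon)\in\Gamma_{x,i}$.

\begin{defi}
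$\PP_l$ consists of the pairs $p$ whose promises have levels below $l$ and which satisfy:
\begin{enumerate}[label=(P\arabic*)]
\item $\wt_i(p)\leq|\phi^p_i|$ for all $i$;
\item $p\leq R(\tau)$ for all $\tau\in\Pi^p$;
\item if $i<l$ and $a^p_{(x,\xi),i}(n)=\varepsilon$, then $p$ verifies $(n,\varepsilon)$ for $\Gamma_{x,i}$.
\end{enumerate}
We put $\PP=\PP_{\omega_1}$, and denote the empty condition by $\mathbf 1$.
\end{defi}

A member of $\PP_l$ may have non-blank registers at any level. It belongs to $\PP$ if its $a$-registers of level $\geq l$ are blank. If $q\leq p$, then $q$ inherits (P2) and (P3) for all promises and values that it shares with $p$. We use this without further mention.

For $p\in\PP_l$ and $i\leq l$, let $p\res i\in\PP_i$ be obtained by dropping the promises of level $\geq i$ and keeping the whole state. If $q\leq_i p\res i$ in $\PP_i$, then adding the dropped promises to $q$ gives a $\leq_i$-extension of $p$ in $\PP_l$. We refer to this as \emph{gluing}.

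Recursively, a condition $p$ is \emph{$S$-supported} if $b^p=b^p|S$ and all its promises are $S$-supported. A promise $\tau$ is \emph{$S$-supported} if its level is below $\delta_S$ and all conditions occurring in $R(\tau)$ or in its tree are $S$-supported. The requirements on a promise $\tau$ of level $l$ are:
\begin{enumerate}[label=(T\arabic*)]
\item for every node $t$ and every $p\in\PP_l$ with $p\leq R(\tau_t)$, there are $q\leq_l p$ in $\PP_l$ and an immediate successor $t'$ of $t$ with $q\leq R(\tau_{t'})$;
\item $\tau$ is $S$-supported for some support $S$.
\end{enumerate}
Every object satisfying these requirements is a promise. In particular, each $\tau_t$ is one.

It remains to choose the guards. Every condition has a support, there are $\lambda$ supports, and by induction at most $\beth_{l+2}$ members of $\PP_l$ have a given support when $l<\omega_1$. Thus $|\PP_l|\leq\lambda$, and we can fix a list of length $\lambda$ of all countable subsets of $\PP_l\times\omega\times2$. We let $\Gamma_{x,l}$ be the $x(l)$-th set in the list, provided that this choice satisfies:
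\begin{enumerate}[label=(G\arabic*)]
\item no member of $\PP_l$ verifies both $(n,0)$ and $(n,1)$ for $\Gamma_{x,l}$, for any $n$;
\item for all $p\in\PP_l$, $m\in\omega$ and finite $C\subseteq l+1$, there are $q\leq_l p$ in $\PP_l$ and $n\geq m$ such that $q$ verifies $(n,1)$ for every $\Gamma_{x,i}$ with $i\in C$.
\end{enumerate}
Otherwise $\Gamma_{x,l}$ is the \emph{trivial guard} $\{(\mathbf 1,n,1):n\in\omega\}$. This guard always satisfies both requirements, by gluing and (G2) at earlier levels. The recursion is now complete.

\subsection*{Extending conditions}

Call $p$ \emph{roomy} if $3\wt_i(p)\leq|\phi_i^p|$ for all $i$.

\begin{lem}\label{lem:length}
Let $p\in\PP_l$.
\begin{enumerate}[label=(\roman*)]
\item For $i<l$ and $m\in\omega$, there is $q\leq_{i+1}p$ such that $|\phi_i^q|\geq m$, $\wt_i(q)\leq\wt_i(p)$, and no register of level $i$ other than $\phi_i$ is changed.
\item For $j\leq l$, there is $q\leq_j p$ with $3\wt_i(q)\leq|\phi_i^q|$ for all $i<j$.
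\end{enumerate}
\end{lem}

\begin{proof}
(i) It suffices to lengthen $\phi_i$ by one. Apply (T1) and gluing to the promises $\tau$ of level $i$ in turn. We get a $\leq_i$-extension lying below each $R(\tau_t)$, for a node $t$ of length one depending on $\tau$. Append rest columns until all the outputs of these nodes are contained in $N$. Then append the union of the outputs to $\phi_i$, which (P1) permits, and replace each $\tau$ by its $\tau_t$.

(ii) Argue by induction on $j$. If $p$ has promises of level below $j$, apply (i) at the largest such level $i$, and then the induction hypothesis for $i$.
\end{proof}

\begin{lem}\label{lem:refresh}
Let $p\in\PP$, let $\gamma=(x,\xi)$ be a block, $H\subseteq\omega_2$ finite and $j<\omega_1$.
\begin{enumerate}[label=(\roman*)]
\item There is $q\leq_j p$ with $H\subseteq H^q_{\gamma,i}$ for all $i<j$.
\item There is $q\leq_{j+1}p$ with $H\subseteq H^q_{\gamma,j}$ in which $j$ is active in $\gamma$.
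\end{enumerate}
\end{lem}

\begin{proof}
We prove both statements by induction on $j$. For (i), if no level below $j$ is active in $\gamma$, simply add $H$ to each $H_{\gamma,i}$ with $i<j$. Otherwise apply (ii) at the largest active level $i<j$, and then add $H$ at the levels strictly between $i$ and $j$.

For (ii), let $H'=H\cup H^p_{\gamma,j}$ and $C=\{c(e):e\in[H']^2\}\cap j$. By (G2) and gluing, there are $n\in\omega\setminus H'$ and a $\leq_j$-extension verifying $(n,1)$ for every $\Gamma_{x,i}$ with $i\in C$. Set $a_{\gamma,i}(n)=1$ for $i\in C$. By (G1) and (P3), this contradicts no existing value. Next make $|\phi_j|>n$ by Lemma \ref{lem:length}(i), and apply (i) to $H'$. So far $H_{\gamma,j}$ has not changed. Finally, set $H_{\gamma,j}=H'$ and $v_{\gamma,j}=n$.
\end{proof}

\begin{cor}\label{cor:normal}
Given $p\in\PP$ and finite sets $T_\gamma\subseteq\omega_2$, almost all empty, there is a roomy $q\leq p$ such that $T_\gamma\subseteq H^q_{\gamma,i}$ whenever $i$ is active in $\gamma$ in $q$.
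\end{cor}

\begin{proof}
Choose $j$ above all active levels and all levels of promises in $p$. With this $j$, apply Lemma \ref{lem:refresh}(i) to each nonempty $T_\gamma$, and then Lemma \ref{lem:length}(ii).
\end{proof}

\section{Reductions and the Chain Condition}\label{sec:red}

Fix a large regular $\theta$. A \emph{suitable model} is a countable elementary submodel of $\mathcal H(\theta)$ which has the construction of \S\ref{sec:forcing} as an element. Let $M$ be suitable, $S=M\cap(\Xi\cup\omega_2)$ and $\delta=M\cap\omega_1$. Then $S$ is a support. Every condition in $M$ has a support in $M$ and is therefore $S$-supported. Since guards are countable, this applies to all conditions occurring in $\Gamma_{x,i}$ for $x,i\in S$.

For $p\in\PP_l$, let $p|S$ consist of $b^p|S$ and the $S$-supported promises of $p$. If $\tau$ is $S$-supported, so is each $\tau_t$. Hence Lemma \ref{lem:lift}(i) gives $p\leq p|S$, and
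\begin{equation}\label{eq:res}
\text{if $p\leq r$ and $r$ is $S$-supported, then $p|S\leq r$.}
\end{equation}
It follows that $p|S$ satisfies (P2) and (P3), so $p|S\in\PP_l$. Also, every $S$-supported member of $\PP_l$ has a roomy $S$-supported $\leq_l$-extension: apply Lemma \ref{lem:length}(ii) and restrict.

Restriction forgets the promises that are not $S$-supported. We now show that they can be simulated by promises that are.

\begin{lem}\label{lem:red}
Let $l\leq\delta$ and $q\in\PP_l$. There is an $S$-supported $\bar q\leq q|S$ in $\PP_l$, with state $b^q|S$, which has the following property. For every roomy $S$-supported $r\leq\bar q$ in $\PP_l$, there is $q'\leq q,r$ in $\PP_l$ such that
\begin{enumerate}[label=(\alph*)]
\item $b^{q'}|S=b^r$;
\item the non-$S$-registers of level $\geq l$ are the same in $q'$ as in $q$;
\item $\wt_j(q')\leq2\wt_j(r)$ for all $j$.
\end{enumerate}
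\end{lem}

We call $\bar q$ a \emph{reduction} of $q$, and $q'$ a \emph{lift of $r$ over $q$}.

\begin{proof}
We use induction on $l$. If $q$ has no promises, let $\bar q=q|S$. Given $r$, lift its state by Lemma \ref{lem:lift}(ii) and attach the promises of $r$. Then (P3) is inherited from $r$ for $S$-registers, and from $q$ for the others.

Otherwise let $i<l$ be the largest level of a promise of $q$. Let $\tau^1,\dots,\tau^m$ be the promises of level $i$ in $q$ that are not $S$-supported, where possibly $m=0$. By the induction hypothesis, fix a reduction $\bar p\in\PP_i$ for each $p\in\PP_i$.

A \emph{run} of length $n$ consists of conditions
\[q\res i=q_0\geq q_1\geq\dots\geq q_n\]
in $\PP_i$, all having the same non-$S$-registers of level $\geq i$, and a node $t^\mu$ of length $n$ of each $\tau^\mu$, such that $q_k\leq R(\tau^\mu_{t^\mu\res k})$ for all $k\leq n$ and all $\mu$. Its \emph{trace} is the sequence
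\[\big\langle(\{\bar q_{k+1}\},o_k):k<n\big\rangle,\]
where $o_k$ is the union of the outputs of $t^1(k),\dots,t^m(k)$. Let $\sigma$ have level $i$, let its weight be the sum of the weights of the $\tau^\mu$, let $R(\sigma)=\{\bar q_0\}$, and let its tree be the set of all traces.

\begin{claim}
$\sigma$ is an $S$-supported promise.
\end{claim}

\begin{proof}
Only (T1) needs proof. Let $t$ be the trace of a run ending in $q_n$, and let $p\in\PP_i$ satisfy $p\leq R(\sigma_t)$. By \eqref{eq:res}, $\bar p\leq p|S\leq\bar q_n$. Choose a roomy $S$-supported $r\leq_i\bar p$, and a lift $q'$ of $r$ over $q_n$. Applying (T1) to the $\tau^\mu$ in turn, we find $q_{n+1}\leq_i q'$ and successors of the nodes $t^\mu$ which continue the run. Now
\[\bar q_{n+1}\leq q_{n+1}|S\leq r\leq\bar p.\]
Choose a roomy $S$-supported $r'\leq_i\bar q_{n+1}$, and a lift $p'$ of $r'$ over $p$.

The $S$-registers of level $\geq i$ are the same in all of $p$, $\bar p$, $r$, $q'$, $q_{n+1}$, $\bar q_{n+1}$, $r'$ and $p'$. By (b), the other registers of level $\geq i$ agree in $p'$ and $p$. Thus $p'\leq_i p$ and $p'\leq\bar q_{n+1}$, so the trace of the longer run is the required successor of $t$.
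\end{proof}

Let $\bar q$ be obtained from $\bar q_0$ by adding $\sigma$ and the $S$-supported promises of level $i$ in $q$. Then $\wt_i(\bar q)\leq\wt_i(q)$, and $\bar q\leq\bar q_0,q|S$ with the same state. Hence $\bar q\in\PP_l$.

Suppose that $r\leq\bar q$ is roomy and $S$-supported. It contains $\sigma_t$ for a trace $t$ of length $n=|\phi_i^r|-|\phi_i^q|$, whose outputs are contained in the corresponding new entries of $\phi_i^r$. Choose a run with trace $t$, ending in $q_n$ and with nodes $t^\mu$. By (P2), $r\res i\leq\bar q_n$. Take a lift of $r\res i$ over $q_n$ in $\PP_i$. Form $q'$ by adding to it the promises of $r$ of level $\geq i$ and the promises $\tau^\mu_{t^\mu}$.

The total weight of the $\tau^\mu_{t^\mu}$ is at most the weight of $\sigma_t\in\Pi^r$. This gives (c), and (P1) follows as $r$ is roomy. Clearly (a) and (b) hold and $q'\leq r$. We also have $q'\leq q$. For promises of level below $i$ this follows from $q'\leq q_n\leq q\res i$, for the $S$-supported ones of level $i$ from $r\leq\bar q$, and for the $\tau^\mu$ from the choice of the run. The promises $\tau^\mu_{t^\mu}$ satisfy (P2) because $q'\leq q_n$. Finally, each $a$-register of level in $[i,l)$ is taken from $r$ or from $q$, so (P3) holds.
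\end{proof}

If we describe the sets $H_{\gamma,i}$ by listing their members and the heights of those members, a state becomes a finite object. Let $Z(p)$ be the finite set of \emph{parameters} in this description of $b^p$. These are the members of $\Xi\cup\omega_2$ occurring in the domain, in the indices of non-blank registers of types $\phi,a,v,E$, in the blocks $\gamma$ with $H_{\gamma,0}\neq\emptyset$, or as members of some $H_{\gamma,0}$ or their heights.

A condition $r$ is a \emph{copy of $p$ over} $Z_0\subseteq Z(p)$ if $b^r$ is obtained from $b^p$ by renaming parameters along a bijection $h:Z(p)\to Z(r)$ which fixes $Z_0$ pointwise, preserves membership in $\Xi$ and the order of ordinals, and satisfies $\wt_{h(i)}(r)=\wt_i(p)$ whenever $\phi^p_i$ is not blank. In our applications $Z_0$ contains all natural numbers in $Z(p)$. Over a given finite $Z_0$ there are only countably many classes of copies.

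A \emph{limit model} is the union of an $\in$-chain of suitable models of length $\omega$. Every member of $\mathcal H(\theta)$ belongs to a limit model. The next proposition is the central property of the forcing.

\begin{prp}\label{prp:pure}
Let $M$ be a limit model, $\delta=M\cap\omega_1$, and let $D\in M$ be dense and open in $\PP$. If $\delta\leq l\leq\omega_1$ and $q\in\PP_l$, then there are $r\in D\cap M$ and $q^*\in\PP_l$ with $q^*\leq_\delta q$ and $q^*\leq r$.
\end{prp}

\begin{proof}
By gluing we may assume $l=\delta$. Choose a suitable $M_0\in M$ with $D\in M_0$ such that, for $\delta_0=M_0\cap\omega_1$, the condition $q$ has no promises and no non-blank registers of types $\phi,a,v,E$ at levels in $[\delta_0,\delta)$. Put $S=M_0\cap(\Xi\cup\omega_2)$. Then $q\in\PP_{\delta_0}$. Let $\bar q$ be its reduction with respect to $M_0$, and note that $\bar q\in\PP$.

By Corollary \ref{cor:normal}, there is a roomy $p\leq\bar q$ in $D$ such that
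\begin{equation}\label{eq:tail}
H^q_{\gamma,\delta_0}\subseteq H^p_{\gamma,i}\quad\text{whenever $i$ is active in $\gamma$ in $p$.}
\end{equation}
Let $q'\in\PP_{\delta_0}$ be a lift of $p|S$ over $q$. Its registers of level $\geq\delta_0$ are those of $q$, so $q'\in\PP_\delta$ and $q'\leq_\delta q$. Also $b^{q'}|S=b^p|S$ and $\wt_i(q')\leq2\wt_i(p)$ for all $i$.

Put $Z_0=Z(p)\cap S$. The set of copies of $p$ over $Z_0$ lying in $D$ belongs to $M_0$. For every countable $C\in M_0$ it has a member whose parameters outside $Z_0$ avoid $C$, namely $p$. By elementarity this holds for every countable $C$. Applying it inside $M$ to $S\cup(Z(q')\cap M)$, we obtain a copy $r\in D\cap M$, with renaming $h$, such that
\begin{equation}\label{eq:disj}
(Z(r)\setminus Z_0)\cap(S\cup Z(q'))=\emptyset.
\end{equation}

We amalgamate $q'$ and $r$. They have the same $N$. By \eqref{eq:disj}, any block, coordinate or sealed pair occurring in both has all its parameters in $S$. On common coordinates and common sealed pairs both agree with $p$. The same holds below level $\delta_0$ for the $\phi_i$ and for the $a$- and $v$-registers of $S$-blocks. At levels in $[\delta_0,\delta)$ these registers are blank in $q'$, and at levels $\geq\delta$ all registers are blank in $r$. We can therefore take the union of the two states, putting $H_{\gamma,j}=H^{q'}_{\gamma,j}\cup H^r_{\gamma,j}$.

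Only (S3) is in question, and only for an $S$-block $\gamma$ and an active level $j<\delta$. Such a level is active in $r$, say $j=h(i)$, and $v=v^r_{\gamma,j}=v^p_{\gamma,i}$. We have
\[H^r_{\gamma,j}=h[H^p_{\gamma,i}]\qquad\text{and}\qquad H^{q'}_{\gamma,j}\subseteq H^p_{\gamma,i}.\]
The inclusion is an equality if $j<\delta_0$, and otherwise follows from \eqref{eq:tail}. In particular, $v\notin H_{\gamma,j}$.

Let $e\in[H_{\gamma,j}]^2$ with $c(e)<j$. If $e\subseteq H^r_{\gamma,j}$, then $v$ is certified for $e$ in $r$. If not, $e$ has a member in $H^{q'}_{\gamma,j}\setminus S$, so by \eqref{eq:disj} it is not sealed in $r$. Suppose that it is sealed in $q'$. Then $e\subseteq Z(q')$, so \eqref{eq:disj} gives $e\subseteq H^p_{\gamma,i}$. Moreover $c(e)<\delta_0$ by the choice of $M_0$, and hence $c(e)<i$. Thus $v$ is certified for $e$ in $p$ by an $S$-register, and so also in $q'$. In the remaining case $e$ is sealed in neither condition. We then seal it, letting $E_{\gamma,e}$ be the set of all values $v_{\gamma,j'}$ in the union. This affects only registers of level below $\delta$.

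We now have a state that is one static step below both $b^{q'}$ and $b^r$. Attach the promises $\Pi^{q'}\cup\Pi^r$ to obtain $q^*$. At a level $i<\delta_0$ their weight is at most $3\wt_i(p)\leq|\phi_i^p|$, and at other levels only $r$ contributes. Hence $q^*\in\PP_\delta$, $q^*\leq_\delta q$ and $q^*\leq r$.
\end{proof}

\begin{cor}
$\PP$ is ccc.
\end{cor}

\begin{proof}
Let $\mathcal A$ be a maximal antichain, $D$ the set of conditions below its members, and $M$ a limit model containing $\mathcal A$. By Proposition \ref{prp:pure}, $D\cap M$ is predense. So is $\mathcal A\cap M$, and therefore $\mathcal A\subseteq M$.
\end{proof}

\section{The Generic Extension}\label{sec:ext}

We can always add a coordinate to the domain, seal a pair, append a rest column, and lengthen $\phi_i$. A generic filter for $\PP$ thus yields functions $f_{\gamma,\alpha}\in\omega^\omega$, finite sets $E_{\gamma,e}$ and slaloms $\phi_i$. Put $d_i(n)=\max(\phi_i(n)\cup\{0\})$.

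\begin{lem}\label{lem:capture}
$\PP$ forces that for every $g\in\omega^\omega$ and all sufficiently large $i<\omega_1$, the slalom $\phi_i$ captures $g$, and $\phi_{i+1}$ captures $n\mapsto g\res d_i(n)$.
\end{lem}

\begin{proof}
Let $M$ be a limit model containing a name $\dot g$, and let $i\geq M\cap\omega_1$. Any condition extends to some $p$ with $\wt_i(p)<|\phi_i^p|=n_0$. Let $\tau$ have level $i$, weight $1$ and $R(\tau)=\emptyset$. Let its tree consist of all finite sequences whose $k$-th term has the form $(\{r\},\{m\})$, where $r\in\PP\cap M$ forces $\dot g(n_0+k)=m$. Then (T2) is clear, and (T1) follows from Proposition \ref{prp:pure}. Add $\tau$ to $p$. By (P2) and the definition of the order, the resulting condition forces $\dot g(n)\in\phi_i(n)$ for all $n\geq n_0$.

For the second assertion, argue in the same way at level $i+1$, using $k$-th terms $(\{r,s\},\{m\})$ of the following kind. The condition $s$ has no promises, empty domain, and no non-blank register except $\phi_i$, which has length greater than $n=n_0+k$. Thus $s$ determines $d_i(n)$. The condition $r\in\PP\cap M$ decides the restriction of $\dot g$ to this number, and $m$ codes that restriction. To check (T1), first lengthen $\phi_i$ by Lemma \ref{lem:length}(i), and then apply Proposition \ref{prp:pure}.
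\end{proof}

\begin{lem}\label{lem:pair}
Let $\gamma$ be a block, $i<\omega_1$ and $n\in\omega$. Then $\PP$ forces that every $Y\in[\omega_2]^{\aleph_2}$ includes a pair $e$ with $c(e)=i$ and $n\notin E_{\gamma,e}$.
\end{lem}

\begin{proof}
Let $p$ force $\dot Y\in[\omega_2]^{\aleph_2}$. For $\aleph_2$ many $\alpha$, choose $p_\alpha\leq p$ which forces $\alpha\in\dot Y$ and has $(\gamma,\alpha)$ in its domain. By Corollary \ref{cor:normal}, we may assume that $p_\alpha$ is roomy and that $n\in H_{\gamma,j}$ for each $j$ active in $\gamma$. In particular, no $v_{\gamma,j}$ equals $n$.

After thinning out, the sets $Z(p_\alpha)$ form a $\Delta$-system whose root $Z_0$ contains all their countable ordinals, $\alpha\notin Z_0$, and the $p_\alpha$ are copies of one another over $Z_0$. Choose $\alpha,\beta$ among the remaining indices with $c(\{\alpha,\beta\})=i$, and take the union of the two states.

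In a block $\gamma'$ occurring in both, they have the same active levels and values $v_{\gamma',j}$. A pair in $H^{p_\alpha}_{\gamma',j}\cup H^{p_\beta}_{\gamma',j}$ which lies in neither set has one member in $Z(p_\alpha)\setminus Z_0$ and the other in $Z(p_\beta)\setminus Z_0$, so it is sealed in neither condition. The same is true of $\{\alpha,\beta\}$ in $\gamma$. Seal all these pairs, using the set of $v$-values of the block concerned. This gives a state, and by roominess we may attach the promises of both conditions. The resulting common extension forces that $e=\{\alpha,\beta\}$ is as required.
\end{proof}

\begin{lem}\label{lem:arrays}
Suppose that $\PP$ forces $\langle\dot X_\eta:\eta<\omega_1\rangle$ to be a sequence of subsets of $\omega$ with all finite intersections infinite. There are $x\in\Xi$ and a strictly increasing sequence $\langle\delta_\eta:\eta<\omega_1\rangle$ of countable ordinals with the following property. If $\dot A_{\delta_\eta}=\dot X_\eta$, and $\dot A_i=\check\omega$ for all other $i$, then $\langle f_{(x,\xi),\alpha}:\xi,\alpha<\omega_2\rangle$ is forced to be an array for the $\phi_i$ and the $\dot A_i$.
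\end{lem}

\begin{proof}
For each $\eta$ and $n$, fix a maximal antichain deciding whether $n\in\dot X_\eta$. Let $\Gamma^\eta$ consist of the triples $(r,n,\varepsilon)$, where $r$ belongs to this antichain and $\varepsilon$ is the truth value it decides. By the ccc, $\Gamma^\eta$ is countable. Choose limit models $M_\eta$ containing $\Gamma^\zeta$ for all $\zeta\leq\eta$, so that the ordinals $\delta_\eta=M_\eta\cap\omega_1$ strictly increase. Then $\Gamma^\eta\subseteq\PP_{\delta_\eta}\times\omega\times2$. Let $x(\delta_\eta)$ be an index of $\Gamma^\eta$, and let all other $x(i)$ be indices of the trivial guard.

We check by induction that $\Gamma_{x,\delta_\eta}=\Gamma^\eta$. If two conditions occurring in $\Gamma^\eta$ have a common extension in $\PP_{\delta_\eta}$, then its restriction to $M_\eta\cap(\Xi\cup\omega_2)$ is a common extension in $\PP$, by \eqref{eq:res}. This proves (G1). Next, fix $m$ and finitely many $\zeta\leq\eta$. The conditions which, for some $n\geq m$, verify $(n,1)$ for all these $\Gamma^\zeta$ form a dense open subset of $\PP$ belonging to $M_\eta$. Proposition \ref{prp:pure} now gives (G2).

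For (A1), Lemma \ref{lem:pair} shows that it is enough to prove the displayed inclusion whenever $c(\{\xi,\xi'\})=i$. Put $\gamma=(x,\xi)$ and $\gamma'=(x,\xi')$, and fix $\alpha,\alpha'$. By Lemma \ref{lem:refresh}, densely many conditions have $i$ active in both blocks, $\alpha\in H_{\gamma,i}$, $\alpha'\in H_{\gamma',i}$, and both coordinates in the domain. Each later column $k$ is appended to a state with $N=k$. By (L2), the number $m=\min\{f_{\gamma,\alpha}(k),f_{\gamma',\alpha'}(k)\}$ is less than the length of $\phi_i$ in that state. Hence $\phi_i(m)\subseteq k$.

For (A2), put $\gamma=(x,\xi)$. Again by Lemma \ref{lem:pair}, it is enough to prove the finiteness assertion for each $e=\{\alpha,\beta\}$ with $c(e)=i$, taking $E=E_{\gamma,e}$. Suppose that $p$ forces $u,u'\notin\dot A_i\cup E_{\gamma,e}$. Extend $p$ so that $e$ is sealed, both coordinates are in the domain, $(u,0)$ and $(u',0)$ are verified for $\Gamma_{x,i}$, and $u,u'\in H_{\gamma,i}$. We can then set $a_{\gamma,i}(u)=a_{\gamma,i}(u')=0$, which by (G1) contradicts no existing value. From this point on $u,u'\in B_{\gamma,e}$. By (L1), no later column takes the values $u,u'$ at these two coordinates.
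\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Using $2^{\aleph_1}=\aleph_2$, choose $M^*\prec\mathcal H(\theta)$ of size $\aleph_2$ which contains the construction, includes $\omega_2$, and is closed under $\omega_1$-sequences. Let $\mathbb Q=\PP\cap M^*$. By elementarity, compatibility in $\mathbb Q$ agrees with compatibility in $\PP$, so $\mathbb Q$ is ccc. Each maximal antichain of $\mathbb Q$ belongs to $M^*$, and is therefore maximal in $\PP$. Thus, if $G$ is $\PP$-generic, $G\cap\mathbb Q$ is $\mathbb Q$-generic. Our model is $\mathbf V'=\mathbf V[G\cap\mathbb Q]$. It satisfies $\cc\leq\aleph_2$.

The sequence $\langle\phi_i:i<\omega_1\rangle$ belongs to $\mathbf V'$, since each of its entries is decided by a maximal antichain contained in $M^*$. For the same reason, $\langle f_{(x,\xi),\alpha}:\xi,\alpha<\omega_2\rangle\in\mathbf V'$ whenever $x\in M^*$. By Lemma \ref{lem:capture}, $\cof(\mathcal N)=\mathfrak d=\aleph_1$ in $\mathbf V'$.

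(i) Let $\W$ be a filter in $\mathbf V'$ with base $\{X_\eta:\eta<\omega_1\}$. Choose nice $\mathbb Q$-names for the $X_\eta$ which are forced to have infinite finite intersections. The sequence of names belongs to $M^*$, so we can find $x\in M^*$ as in Lemma \ref{lem:arrays}. The resulting family is an array in $\mathbf V[G]$, and hence in $\mathbf V'$, as both models have the same cardinals. By Proposition \ref{prp:array}, $\W$ is Kat\v{e}tov below every ultrafilter of $\mathbf V'$. In particular \textsf{CH} fails, since under \textsf{CH} there is a $P$-point, which is not above the dual of $\mathrm{Fin}\times\mathrm{Fin}$. So $\cc=\aleph_2$ and (i) holds.

(ii) Work in $\mathbf V'$, and suppose that there is an $\I$-ultrafilter. By (i), no filter with at most $\aleph_1$ generators contains $\I^*$. Let $\mathcal F$ be a filter with at most $\aleph_1$ generators and let $f\in\omega^\omega$. We claim that $f^{-1}[A]$ meets every member of $\mathcal F$ for some $A\in\I$. This is clear if $f$ is bounded on a member of $\mathcal F$. Otherwise the sets $f[X]$, $X\in\mathcal F$, and the cofinite sets generate a filter with at most $\aleph_1$ generators. That filter omits $\omega\setminus A$ for some $A\in\I$, and this $A$ works. We can therefore extend $\mathcal F$ to an $\I$-ultrafilter by treating all $f$ in a recursion of length $\omega_2$. The converse is trivial.

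(iii) In $\mathbf V'$, let $\mathcal R_\eta$ be the set of $A\subseteq\omega$ such that $\phi_{i+1}$ captures $n\mapsto\chi_A\res d_i(n)$ for all $i\geq\eta$, where $\chi_A$ is the characteristic function of $A$. These sets increase with $\eta$, and they cover $\mathcal P(\omega)$ by Lemma \ref{lem:capture}. Given $g$ and $\eta$, choose $i\geq\eta$ such that $\phi_i$ captures $g$. Then $g(n)\leq d_i(n)$ for almost all $n$, so $\phi_{i+1}$ yields a slalom capturing $n\mapsto A\cap g(n)$ for all $A\in\mathcal R_\eta$. Thus each $\mathcal R_\eta$ is slim.

If $\I$ is an $F_{\sigma\delta}$ ideal, Proposition \ref{prp:slim} gives an $\aleph_1$-generated filter containing $\I^*$. By (i), $\I^*\leq_K\U$ for every ultrafilter $\U$, so there is no $\I$-ultrafilter.
\end{proof}

\section*{Open Problems}

The pigeonhole argument of Proposition \ref{prp:array} deals with filters having $\aleph_1$ generators. This is why we took $\cc=\aleph_2$.

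\begin{problem}
Is statement (i) of Theorem \ref{main} consistent with $\cof(\mathcal N)=\aleph_1$ and $\cc>\aleph_2$?
\end{problem}

The proof of (iii) applies to every analytic ideal all of whose restrictions to positive sets are separated from their dual filters by $F_\sigma$ sets. We do not know whether the restrictions are needed.

\begin{problem}
Is it consistent that there is no $\I$-ultrafilter for any analytic ideal $\I$ which is separated from $\I^*$ by an $F_\sigma$ set?
\end{problem}

The Silver model contains neither $P$-points \cite{silver} nor Laver ultrafilters \cite{laver}.

\begin{problem}
Are there hereditarily rapid ultrafilters in the Silver model?
\end{problem}

\begin{thebibliography}{99}
\setlength{\itemsep}{2pt}

\bibitem{BJ} T. Bartoszy\'nski and H. Judah. \emph{Set Theory: On the Structure of the Real Line}. A K Peters, 1995.

\bibitem{baum} J. E. Baumgartner. Ultrafilters on $\omega$. \emph{J. Symbolic Logic} 60 (1995), 624--639.

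\bibitem{cancino} J. Cancino-Manr\'iquez. Every maximal ideal may be Kat\v{e}tov above of all $F_\sigma$ ideals. \emph{Trans. Amer. Math. Soc.} 375 (2022), 1861--1881.

\bibitem{isbell} J. Cancino-Manr\'iquez and J. Zapletal. On the Isbell problem. arXiv:2410.08699.

\bibitem{silver} D. Chodounsk\'y and O. Guzm\'an. There are no P-points in Silver extensions. \emph{Israel J. Math.} 232 (2019), 759--773.

\bibitem{HL} D. Chodounsk\'y, O. Guzm\'an and M. Hru\v{s}\'ak. HL ideals and Sacks indestructible ultrafilters. arXiv:2110.07945.

\bibitem{easy} D. Chodounsk\'y, O. Guzm\'an and J. Verner. An easy proof that there may be no P-points. arXiv:2608.26454.

\bibitem{DSR} G. Debs and J. Saint Raymond. Filter descriptive classes of Borel functions. \emph{Fund. Math.} 204 (2009), 189--213.

\bibitem{pospisil} O. Guzm\'an and M. Hru\v{s}\'ak. On Posp\'i\v{s}il ideals. \emph{Topology Appl.} 259 (2019), 242--250.

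\bibitem{block} M. E. Habi\v{c}, J. D. Hamkins, L. D. Klausner, J. Verner and K. J. Williams. Set-theoretic blockchains. \emph{Arch. Math. Logic} 58 (2019), 965--997.

\bibitem{laver} S. Horvath and T. \"Ozalp. Laver ultrafilters. arXiv:2602.01478.

\bibitem{hrusak} M. Hru\v{s}\'ak. Combinatorics of filters and ideals. \emph{Contemp. Math.} 533 (2011), 29--69.

\bibitem{hausdorff} M. Hru\v{s}\'ak and D. Meza-Alc\'antara. Kat\v{e}tov order, Fubini property and Hausdorff ultrafilters. \emph{Rend. Istit. Mat. Univ. Trieste} 44 (2012), 503--511.

\bibitem{souslin} H. Judah and S. Shelah. Souslin forcing. \emph{J. Symbolic Logic} 53 (1988), 1188--1207.

\bibitem{LR} M. Laczkovich and I. Rec{\l}aw. Ideal limits of sequences of continuous functions. \emph{Fund. Math.} 203 (2009), 39--46.

\bibitem{nwd} S. Shelah. There may be no nowhere dense ultrafilter. In \emph{Logic Colloquium '95}, Lecture Notes in Logic 11, Springer, 1998, 305--324.

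\bibitem{template} S. Shelah. Two cardinal invariants of the continuum ($\mathfrak d<\mathfrak a$) and FS linearly ordered iterated forcing. \emph{Acta Math.} 192 (2004), 187--223.

\bibitem{solecki} S. Solecki. Filters and sequences. \emph{Fund. Math.} 163 (2000), 215--228.

\bibitem{todor} S. Todor\v{c}evi\'c. Partitioning pairs of countable ordinals. \emph{Acta Math.} 159 (1987), 261--294.

\bibitem{wimmers} E. L. Wimmers. The Shelah P-point independence theorem. \emph{Israel J. Math.} 43 (1982), 28--48.

\end{thebibliography}

\end{document}
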